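\documentclass[11pt]{amsart}

\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\def\R{\mathbb{R}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\div}{\mathrm{div}}
\newcommand{\cE}{\mathcal{E}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Singular minimizers in dimension three]{Singular minimizers of the anisotropic Bernoulli problem in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
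We show that minimizers of the one-phase Bernoulli functional with a smooth and uniformly elliptic anisotropy can have singular free boundaries in dimension three. For every growth exponent $p>1$ and every cylindrical anisotropy whose Wulff shape is close enough to a double cone, we obtain from an ordinary differential equation a one-homogeneous global minimizer which is not flat. No such minimizer exists in the plane for a regular anisotropy, so the critical dimension of the anisotropic problem is three.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

We study the minimizers of the one-phase functional
\begin{equation}\label{J}
J(v,A)=\int_A\Big(\frac1p\,\phi(\nabla v)^p+\frac1{p'}\,\chi_{\{v>0\}}\Big)\,dy,
\end{equation}
where $A\subset\R^d$ is open, $\phi$ is a norm on $\R^d$, $1<p<\infty$ and $p'=p/(p-1)$. The two coefficients are only a normalization. Formally, a nonnegative minimizer solves the anisotropic Bernoulli problem
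\begin{equation}\label{bern}
\div\big(\phi(\nabla u)^{p-1}\nabla\phi(\nabla u)\big)=0\ \text{ in }\{u>0\},\qquad \phi(\nabla u)=1\ \text{ on }\partial\{u>0\}.
\end{equation}
The Euclidean norm and $p=2$ give the functional of Alt and Caffarelli \cite{ac}. The local structure of the free boundary $\partial\{u>0\}$ is described by minimizers in the whole space.

\begin{definition}
A \emph{global minimizer} is a Lipschitz function $u:\R^d\to[0,+\infty)$ such that $J(u,B)\leq J(v,B)$ for every ball $B$ and every $v\in u+W^{1,p}_0(B)$. It is \emph{flat} if $u(y)=(\omega\cdot y-b)_+$ with $\phi(\omega)=1$ and $b\in\R$.

A \emph{singular cone} is a positively $1$-homogeneous global minimizer which is neither flat nor identically zero.
\end{definition}

A central question in the theory is to find the \emph{critical dimension}, that is, the least $d$ in which a singular cone exists. For the Laplacian it governs the size of the singular set \cite{weiss}. In that case singular cones were excluded for $d=2$ in \cite{ac}, for $d=3$ by Caffarelli, Jerison and Kenig \cite{cjk}, and for $d=4$ by Jerison and Savin \cite{js}, while De Silva and Jerison \cite{dsj} found one for $d=7$. The recent preprint \cite{oai} excludes $d=5,6$, so that the critical dimension is seven. Much less is known for nonlinear operators. Full regularity in the plane was proved in \cite{acf} for uniformly elliptic integrands depending on $|\nabla v|$. For the $p$-Laplacian it was proved in the plane in a range of exponents containing $[2,\infty)$ \cite{dp}, and in $\R^3$ for $p$ close to $2$ \cite{pet}.

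The corresponding question for anisotropic perimeters is settled: minimizing boundaries are smooth in $\R^3$ \cite{ssa}, and Morgan \cite{morgan} found a singular one in $\R^4$. See also \cite{my} for the anisotropic Bernstein problem and \cite{lwww} for the anisotropic Allen--Cahn equation. For \eqref{J}, to our knowledge, no singular cone was known in dimension less than seven for any smooth uniformly elliptic norm.

In this paper we prove that, within the class of such norms, the critical dimension is three for every $p$. In particular, the theorem of \cite{cjk} does not extend to anisotropic media. An explicit example is the real analytic norm
\begin{equation}\label{example}
\phi_m(x,z)=\Big(\big(|x|^2+\tfrac1m z^2\big)^m+\big(\tfrac1m|x|^2+z^2\big)^m\Big)^{\frac1{2m}},\qquad (x,z)\in\R^{d-1}\times\R,
\end{equation}
which admits a singular cone for every $d\geq3$, once the integer $m$ is large enough (Corollary \ref{cor}). In Section \ref{plane} we show that there are no singular cones in the plane, adapting an argument of Savin and Valdinoci \cite{sv}. In Section \ref{cones} we construct the anisotropic versions of the double cone of \cite{ac}. In Section \ref{sing} we prove our main result, Theorem \ref{main}, which states that they are global minimizers for all cylindrical anisotropies close to a crystalline one.

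The starting point is the idea used by Cesaroni, Kr\"oner and Novaga \cite{ckn} to construct bowl solitons. For an anisotropy of the form $F(\xi(x),z)$, one looks for solutions depending on $x$ only through the dual norm $\xi^0(x)$, and is led to an ordinary differential equation. This equation can be solved explicitly for $F(t,s)=\max(|t|,|s|)$, one of the two crystalline cases worked out in \cite{ckn}. In our problem the crystalline solution is calibrated, but this alone says nothing about smooth norms, see Remark \ref{remcr}. We show that for nearby norms the calibration fails by two small error terms, and that in dimension at least three both are absorbed by a Hardy type inequality. The comparison families of sub- and supersolutions used in \cite{dsj} are not needed.

\section{Definitions and preliminary results}

Given a norm $\phi$ on $\R^d$, we denote by $\phi^0(y)=\max_{\phi(\zeta)\leq1}\zeta\cdot y$ the dual norm, and by $W_{\phi^0}=\{\phi^0\leq1\}$ the Wulff shape. We say that $\phi$ is \emph{regular} if
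\begin{equation}\label{reg}
\phi\in C^2(\R^d\setminus\{0\})\quad\text{and}\quad\phi^2\text{ is uniformly convex.}
\end{equation}
In this case $\phi^0$ is also regular, and the Hessian of $\phi^p$ is positive definite outside the origin. Moreover, $\nabla\phi(\zeta)$ is the point of $\partial W_{\phi^0}$ with exterior normal parallel to $\zeta$, and $\nabla\phi(\zeta)\cdot\zeta=\phi(\zeta)$.

\begin{definition}
Let $d=N+1$. As in \cite{ckn}, a norm $\phi$ is \emph{cylindrical} if
\begin{equation}\label{cil}
\phi(x,z)=F(\xi(x),z),\qquad(x,z)\in\R^N\times\R,
\end{equation}
where $\xi$ is a norm on $\R^N$ and $F$ is a norm on $\R^2$ which is even in each variable.
\end{definition}

Both $F$ and $F^0$ are nondecreasing in the absolute value of each variable. We shall compare $F$ with $F_\infty(t,s)=\max(|t|,|s|)$ through the condition
\begin{equation}\label{close}
(1-\delta)F_\infty\leq F\leq(1+\delta)F_\infty,\qquad 0<\delta\leq\tfrac12 .
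\end{equation}
By duality, \eqref{close} implies
\begin{equation}\label{diamond}
1-\delta\leq|\alpha|+|\beta|\leq1+\delta\qquad\text{whenever }F^0(\alpha,\beta)=1.
\end{equation}

For cylindrical norms, minimality can be checked in two variables. On the quadrant $\Pi=(0,+\infty)^2$, with coordinates $(r,z)$, we set
\[
d\mu=r^{N-1}\,dr\,dz,\qquad L(V)=\frac1pF(\nabla V)^p+\frac1{p'}\chi_{\{V>0\}}.
\]
Given a Lipschitz function $U:\overline\Pi\to[0,+\infty)$, a \emph{competitor} for $U$ is a Lipschitz function $V\geq0$ such that $V-U$ has bounded support. No condition is imposed on $\partial\Pi$.

\begin{proposition}\label{reduction}
Assume \eqref{cil}, and suppose that
\begin{equation}\label{min2}
\int_\Pi\big(L(V)-L(U)\big)\,d\mu\geq0\qquad\text{for every competitor }V.
\end{equation}
Then $u(x,z)=U(\xi^0(x),|z|)$ is a global minimizer.
\end{proposition}

\begin{proof}
Let $v=u+\psi$, where $\psi\in W^{1,p}(\R^{N+1})$ has compact support. By \cite[Section 6.6.3]{eg} there are Lipschitz functions $\psi_j\to\psi$ in $W^{1,p}$ with $|\{\psi_j\neq\psi\}|\to0$. After multiplication by a fixed cut-off function, they are supported in a fixed ball $B$. Since $J((u+\psi_j)_+,B)\leq J(u+\psi_j,B)\to J(v,B)$, we may assume that $v$ is Lipschitz and nonnegative.

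Write $x=r\theta$ with $\xi^0(\theta)=1$, so that $dx=r^{N-1}dr\,d\lambda(\theta)$ for a finite measure $\lambda$. The functions $V^\pm_\theta(r,z)=v(r\theta,\pm z)$ are competitors for $U$. As $|\theta\cdot\nabla_xv|\leq\xi(\nabla_xv)$, we have $F(\nabla V_\theta^\pm)\leq\phi(\nabla v)$ almost everywhere. For $u$ this is an equality, because $\xi(\nabla\xi^0)=1$ almost everywhere. It remains to integrate \eqref{min2} in $\theta$.
\end{proof}

\section{Minimizers in the plane}\label{plane}

In this section $d=2$, and $\phi$ is not assumed to be cylindrical. We use the fact that, under \eqref{reg}, Lipschitz weak solutions of the equation in \eqref{bern} are of class $C^1$, see \cite{tolk}. This applies to a global minimizer in its positivity set.

\begin{lemma}\label{samegrad}
Assume \eqref{reg}, and let $u$ be a global minimizer in $\R^2$. If $u(y_1)=u(y_2)>0$, then $\nabla u(y_1)=\nabla u(y_2)$.
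\end{lemma}

\begin{proof}
Let $\tau=y_1-y_2$. For large $R$, let $\eta$ be equal to $1$ in $B_R$, to $2-\log|y|/\log R$ in $B_{R^2}\setminus B_R$, and to $0$ outside $B_{R^2}$. The maps $\Phi_\pm(y)=y\pm\eta(y)\tau$ are bi-Lipschitz, and we set $u_\pm=u\circ\Phi_\pm^{-1}$. All energies below are computed in $B_{R^2}$.

For a matrix $A$ close to $0$, the function $A\mapsto\phi((I+A)^{-T}\zeta)^p\det(I+A)$ has second derivatives bounded by $C|\zeta|^p$. Since $u$ is Lipschitz, a change of variables gives
\[
J(u_+)+J(u_-)-2J(u)\leq C\int_{\R^2}|\nabla\eta|^2\,dy=\frac{2\pi C}{\log R}.
\]
We have $J(\max(u,u_+))+J(\min(u,u_+))=J(u)+J(u_+)$, and both $J(u_-)$ and $J(\min(u,u_+))$ are at least $J(u)$. Therefore
\begin{equation}\label{almost}
J(\max(u,u_+))\leq J(u)+\frac{2\pi C}{\log R}.
\end{equation}
In $B_{R/2}$ the function $\max(u,u_+)$ coincides with $\bar u=\max(u,u(\cdot-\tau))$. Let $\psi\in C^\infty_c(\{\bar u>0\})$ be so small that $\bar u+\psi>0$ on its support. We compare $u$ with $\max(u,u_+)+\psi$, use \eqref{almost}, and let $R\to\infty$. This gives
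\[
\int\big(\phi(\nabla\bar u+\nabla\psi)^p-\phi(\nabla\bar u)^p\big)\,dy\geq0.
\]
So $\bar u$ solves the equation in \eqref{bern} in $\{\bar u>0\}$, and it is $C^1$ there. Both $u$ and $u(\cdot-\tau)$ touch $\bar u$ from below at $y_1$, hence their gradients at $y_1$ agree.
\end{proof}

\begin{theorem}\label{flat2}
Assume \eqref{reg}, and let $u\not\equiv0$ be a global minimizer in $\R^2$ which vanishes at some point. Then $u$ is flat.
\end{theorem}

\begin{proof}
Let $t>0$ be a value of $u$ at which the gradient, which depends only on $t$ by Lemma \ref{samegrad}, is a vector $\omega\neq0$. Such values exist, as $u$ is not constant. The closed set $\{u=t\}$ is a $C^1$ curve with constant normal, hence a union of parallel lines. Moving in the direction $\omega$, the function $u$ crosses the level $t$ only upwards, so there is just one line. The lines given by different values are disjoint, and thus parallel. It follows that $u$ depends on one variable.

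By the equation, $u$ is affine on each component of $\{u>0\}$. Since $u$ vanishes somewhere, each component is a half-plane, and by Lemma \ref{samegrad} there is only one. Hence $u(y)=(\omega\cdot y-b)_+$. The first variation of $J$ along the flow of a field $X\in C^1_c(\R^2;\R^2)$ is
\[
\frac1{p'}\big(1-\phi(\omega)^p\big)\int_{\partial\{u>0\}}X\cdot\nu\,d\mathcal H^1,
\]
where $\nu$ is the exterior normal to $\{u>0\}$. Therefore $\phi(\omega)=1$.
\end{proof}

\section{Double cones for cylindrical anisotropies}\label{cones}

From now on $d=N+1$ with $N\geq2$, and in this section $F$ is regular. We look for a solution of \eqref{bern} of the form $u(x,z)=U(\xi^0(x),|z|)$, where
\begin{equation}\label{U}
U(r,z)=\begin{cases}r\,w(z/r)&\text{if }z<s_0r,\\ 0&\text{if }z\geq s_0r.\end{cases}
\end{equation}
Let $s=z/r$. In the positivity set $\nabla U=(P(s),-Q(s))$, where $Q=-w'$ and $P=w+sQ$. We take $P$ and $Q$ as unknowns, subject to $P'=sQ'$, and we set
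\[
w=P-sQ,\qquad g=F(P,Q),\qquad(\alpha,\beta)=\nabla F(P,Q),\qquad(a,b)=g^{p-1}(\alpha,\beta).
\]
The equation in \eqref{bern} becomes $\div\big(r^{N-1}(a,-b)\big)=0$ in the variables $(r,z)$, that is,
\begin{equation}\label{ode}
sa'+b'=(N-1)a,\qquad\text{or equivalently}\qquad(sa+b)'=Na.
\end{equation}

\begin{lemma}\label{exist}
There exist $s_0>0$ and $P,Q\in C^1([0,s_0])$ which solve $P'=sQ'$ and \eqref{ode}, and satisfy
\[
P>0,\quad Q(0)=0,\quad Q'>0,\quad w>0\text{ in }[0,s_0),\quad w(s_0)=0,\quad g(s_0)=1.
\]
Moreover:
\begin{enumerate}
\item $P,Q,g,\beta$ are nonnegative and nondecreasing, and $\alpha$ is positive and nonincreasing;
\item $w\alpha'+(N-1)Q\alpha\geq0$, so that $\alpha/w^{N-1}$ is nondecreasing in $[0,s_0)$;
\item $1-g^p\leq Np'\,w\,\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G=F^p/p$, so that $(a,b)=\nabla G(P,Q)$. The system reads
\[
P'=sQ',\qquad Q'=\frac{(N-1)\,G_P(P,Q)}{\nabla^2G(P,Q)\,(s,1)\cdot(s,1)}.
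\]
Take a solution with $P(0)=1$ and $Q(0)=0$. Since $F$ is regular and even in $P$, we have $G_P>0$ when $P>0$. Hence $Q'>0$ and $P\geq1$. The right-hand sides are bounded by $C|(P,Q)|$, so the solution exists for all $s\geq0$. As $w'=-Q$, the function $w$ is strictly concave and decreasing, and it has a first zero $s_0$. By homogeneity we can multiply $(P,Q)$ by a constant so that $g(s_0)=1$.

We have $g'=(s\alpha+\beta)Q'\geq0$ and $(Q/P)'=wQ'/P^2\geq0$. Moreover $F_Q(1,t)$ is nondecreasing and $F_P(1,t)$ is nonincreasing for $t\geq0$, because $F_{PQ}(1,t)=-tF_{QQ}(1,t)$. This proves (1).

From $g^p=Pa+Qb$ and $(g^p)'=p(aP'+bQ')$ we get $Pa'+Qb'=(g^p)'/p'$. Eliminating $b'$ by \eqref{ode},
\begin{equation}\label{wa}
wa'+(N-1)Qa=\frac1{p'}(g^p)'.
\end{equation}
In terms of $\alpha$, this is $w\alpha'+(N-1)Q\alpha=(p-1)g'\,(1-w\alpha/g)$. Since $g=P\alpha+Q\beta\geq w\alpha$, we obtain (2). Finally, \eqref{wa} gives $(wa)'=(g^p)'/p'-NQa$. Integrating on $[s,s_0]$, where $a\leq\alpha\leq\alpha(s)$, we find
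\[
\frac1{p'}\big(1-g(s)^p\big)\leq N\int_s^{s_0}Qa\leq N\alpha(s)w(s),
\]
which is (3).
\end{proof}

Next we identify the limit of these solutions as $F$ approaches $F_\infty$. No bound on the derivatives of $F$ is assumed.

\begin{lemma}\label{limit}
For every $\epsilon\in(0,1/2)$ there is $\delta=\delta(\epsilon,N,p)\leq\epsilon$ with the following property. If $F$ satisfies \eqref{close}, then any solution as in Lemma \ref{exist} satisfies $|s_0-1|\leq\epsilon$ and, for all $s\in[0,s_0]$,
\begin{equation}\label{eps}
|w(s)-(1-s)|\leq\epsilon,\qquad|\alpha(s)-(1-s)_+^{N-1}|\leq\epsilon,\qquad1-g(s)^p\leq\epsilon\,w(s).
\end{equation}
\end{lemma}

\begin{proof}
Consider norms $F_j$ satisfying \eqref{close} with $\delta_j\to0$, and the corresponding solutions. Since $g_j\leq1$, we have $P_j,Q_j\leq2$. At $s=0$ we have $\alpha_j(0)=F_j(1,0)\to1$ and $w_j(0)\alpha_j(0)=g_j(0)$. Thus Lemma \ref{exist}(3) bounds $g_j(0)$ and $w_j(0)$ away from zero. The functions $w_j$ are $2$-Lipschitz, so $s_{0,j}$ is bounded away from zero as well.

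Up to a subsequence, $s_{0,j}\to\bar s\in(0,+\infty]$, and by monotonicity all the functions converge pointwise in $[0,\bar s)$. We denote the limits by dropping the index. By concavity $w>0$ in $[0,\bar s)$. Using \eqref{diamond} and \eqref{ode},
\[
\alpha+\beta=1,\qquad\alpha P+\beta Q=g=\max(P,Q),\qquad sa+b=N\int_0^sa.
\]
In particular $\alpha=0$ where $Q>P$, and $\beta=0$ where $P>Q$.

Lemma \ref{exist}(2) gives $\alpha\geq(w/w(0))^{N-1}>0$, hence $Q\leq P$. Suppose that $Q(s')<P(s')$ for some $s'>0$. Then $\beta=0$ in $[0,s']$, so $sa=N\int_0^sa$ and $\int_0^sa=Cs^N$ there. This is impossible, because $a\geq g(0)^{p-1}>0$ and $N\geq2$. Therefore $P=Q$ in $(0,\bar s)$.

It follows that $w=(1-s)Q=-(1-s)w'$ almost everywhere, whence $w=w(0)(1-s)$. As $w$ is positive in $[0,\bar s)$ and $w_j(s_{0,j})=0$, we get $\bar s=1$. Thus $g=w(0)$ in $(0,1)$, and letting $s\to1$ in Lemma \ref{exist}(3) we find $w(0)=1$. Now $1-(1-s)\alpha=N\int_0^s\alpha$, whose solution is $\alpha=(1-s)^{N-1}$.

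The convergence of $w_j$ and $\alpha_j$ is uniform, since these functions are monotone and nonnegative and their limits are continuous and vanish at $s=1$. Finally $g_j(0)\to1$, and
\[
\frac{1-g_j^p}{w_j}\leq\min\Big\{Np'\alpha_j,\ \frac{1-g_j(0)^p}{w_j}\Big\}.
\]
The first term is small for $s$ close to $1$, and the second one tends to zero uniformly away from $s=1$. The lemma follows by contradiction.
\end{proof}

We fix
\[
K=2^{p'},\qquad s_1=\frac1{16K}.
\]
From now on $\epsilon$ is smaller than a constant depending only on $N$ and $p$, and $\delta$ is given by Lemma \ref{limit}. The letters $c,C$ denote positive constants which depend only on $N$ and $p$. In particular, they do not depend on $\epsilon$ or on the ellipticity of $F$.

By concavity and \eqref{eps} we have $Q(s_1)\geq(w(0)-w(s_1))/s_1\geq1/2$. Together with \eqref{diamond} and \eqref{eps}, this gives
\begin{equation}\label{bounds}
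\begin{gathered}
\tfrac12\leq g\leq1\quad\text{and}\quad P,Q\leq2\quad\text{in }[0,s_0],\qquad w\geq\tfrac12\quad\text{in }[0,2s_1],\\
Q\geq\tfrac12,\qquad w\geq\tfrac12(s_0-s),\qquad c\leq sa+b\leq C\qquad\text{in }[s_1,s_0].
\end{gathered}
\end{equation}

The norm $F$ may be almost affine near some of the points $(P(s),Q(s))$. However, for a set of slopes $s$ of definite measure it is convex in a quantitative way. The proof consists in sliding parabolas, as in the Alexandrov--Bakelman--Pucci estimate.

\begin{lemma}\label{good}
There is a compact set $E\subset[s_1,2s_1]$ with $|E|\geq c$ such that, for all $s\in E$, $\zeta\in\R^2$ and $|t|\leq c$,
\begin{equation}\label{convex}
F(\zeta)-\alpha(s)\zeta_1-\beta(s)\zeta_2\geq t\Big(\zeta_1-\frac{P(s)}{Q(s)}\zeta_2\Big)-\frac{t^2}2|\zeta|.
\end{equation}
\end{lemma}

\begin{proof}
Let $I_0=[(1-2s_1)^{N-1},(1-s_1)^{N-1}]$, let $\ell$ be its length, and let $I$ be its middle third. Over $I_0$, the upper boundary of $W_{F^0}$ is the graph of a concave $C^2$ function $h$, and $|h(\gamma)+\gamma-1|\leq\delta$ by \eqref{diamond}.

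Let $A$ be the compact set of the points at which, for some $\bar\gamma\in I$, the function
\[
\gamma\mapsto h(\gamma)+\gamma+\tfrac12(\gamma-\bar\gamma)^2
\]
attains its minimum on $I_0$. At such a point $|\gamma-\bar\gamma|\leq2\sqrt\delta\leq\ell/12$, so $A$ is at distance at least $\ell/4$ from $\partial I_0$. Consequently $\bar\gamma=\gamma+1+h'(\gamma)$ and $0\leq1+h''(\gamma)\leq1$, and the area formula gives $|A|\geq|I|=\ell/3$. By minimality and concavity,
\begin{equation}\label{taylor}
|h(\gamma+t)-h(\gamma)-h'(\gamma)t|\leq\frac{t^2}2\qquad\text{for }\gamma\in A,\ |t|\leq\frac\ell4.
\end{equation}

Set $E=\{s\in[s_1,2s_1]:\alpha(s)\in A\}$. By \eqref{eps} we have $\alpha(E)=A$. By Lemma \ref{exist} and \eqref{bounds} we have $|\alpha'|\leq(N-1)Q\alpha/w\leq C$ in $[s_1,2s_1]$. Hence $|E|\geq c$. For $s\in E$ and $\gamma=\alpha(s)$ we have $h(\gamma)=\beta(s)$ and $h'(\gamma)=-P(s)/Q(s)$. Since $F(\zeta)\geq(\gamma+t)\zeta_1+h(\gamma+t)\zeta_2$, inequality \eqref{convex} follows from \eqref{taylor}.
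\end{proof}

\section{Singular minimizers}\label{sing}

We keep the assumptions and the notation of Section \ref{cones}, and we let $U$ be given by \eqref{U}. We split $\Pi$ into $\Omega=\{z<s_0r\}$ and $Z=\{z\geq s_0r\}$. Setting $a_0=a(s_0)$ and $b_0=b(s_0)$, we define the vector field
\[
\sigma(r,z)=\begin{cases}\big(a(z/r),-b(z/r)\big)&\text{in }\Omega,\\[2pt] \big(a_0s_0\,r/z,\,-b_0\big)&\text{in }Z.\end{cases}
\]
We regard $w$ and $g$ as functions on $\Omega$, and we put $g=1$ in $Z$. Then $F^0(\sigma)\leq g^{p-1}$ in $\Pi$, and $\sigma\cdot\nabla U=g^p$ in $\Omega$. By \eqref{eps} and \eqref{diamond}, we have $0<a_0\leq2\epsilon$ and $1/2\leq b_0\leq2$.

Fix a competitor $V$ and let $\psi=V-U$. We define the \emph{excess} of $V$ by
\[
e=\Big(\frac1pF(\nabla V)^p+\frac1{p'}g^p-\sigma\cdot\nabla V\Big)\chi_{\{V>0\}},\qquad\cE=\int_\Pi e\,d\mu.
\]
By Young's inequality $e\geq0$, and $e$ vanishes outside a bounded set.

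\begin{lemma}\label{identity}
We have
\begin{equation}\label{id}
\int_\Pi\big(L(V)-L(U)\big)\,d\mu=\cE-\frac1{p'}\int_{\Omega\cap\{V=0\}}(1-g^p)\,d\mu-Na_0s_0\int_Z\frac Vz\,d\mu.
\end{equation}
\end{lemma}

\begin{proof}
Since $\nabla V=0$ almost everywhere in $\{V=0\}$, a direct check shows that
\[
L(V)-L(U)-\sigma\cdot\nabla\psi=e-\frac1{p'}(1-g^p)\chi_{\Omega\cap\{V=0\}}.
\]
The field $\sigma$ is bounded and continuous in $\Pi$. By \eqref{ode}, $r^{1-N}\div(r^{N-1}\sigma)$ is zero in $\Omega$, and it equals $Na_0s_0/z$ in $Z$. There is no flux through $\partial\Pi$, because $b(0)=0$ and the weight vanishes for $r=0$. Hence $\int_\Pi\sigma\cdot\nabla\psi\,d\mu=-Na_0s_0\int_ZV/z\,d\mu$.
\end{proof}

To treat all exponents at once we use the even convex function
\[
\Theta(t)=(1+t^2)^{q/2}-1,\qquad q=\min(p,2),
\]
which is just $t^2$ when $p\geq2$. It is comparable to $\min(t^2,|t|^q)$, and for $t\geq0$ and $\lambda\geq1$ it satisfies
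\begin{equation}\label{theta}
\Theta(\lambda t)\leq\lambda^2\Theta(t),\qquad q\,\Theta(t)\leq t\,\Theta'(t)\leq\Theta(2t),\qquad(1+t)\,\Theta'(t)\geq t.
\end{equation}

\begin{lemma}\label{coercive}
The following inequalities hold almost everywhere:
\begin{enumerate}
\item $|\partial_zV|\leq2K+2e$ in $\Pi$;
\item $\Theta(\sigma\cdot\nabla V-g^p)\leq Ce$ in $\{V>0\}$;
\item $\Theta(|\nabla\psi|)\leq Ce$ in $\{V>0\}\cap\{z/r\in E\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $F$ for $F(\nabla V)$. In $\{V>0\}$ we have $e\geq F^p/p-F\geq F-K$. This gives (1), since $|\partial_zV|\leq2F$. It also gives $e\geq c|\nabla V|^p$ when $|\nabla V|$ exceeds a constant depending on $p$, and at such points (2) and (3) are clear. So we may assume that $|\nabla V|\leq C$. We write $e=e_1+e_2$, where
\[
e_1=\frac1pF^p+\frac1{p'}g^p-g^{p-1}F\geq c(F-g)^2,\qquad e_2=g^{p-1}F-\sigma\cdot\nabla V\geq c\,e_2^2.
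\]
Since $\sigma\cdot\nabla V-g^p=g^{p-1}(F-g)-e_2$, we obtain $(\sigma\cdot\nabla V-g^p)^2\leq Ce$, and (2) follows.

Let now $z/r\in E$ and $\zeta=(\partial_rV,-\partial_zV)$. Choosing for $t$ in \eqref{convex} a small multiple of $\zeta_1-P\zeta_2/Q$, we get $e_2\geq c(\zeta_1-P\zeta_2/Q)^2$. Thus the squares of the two linear forms
\[
\zeta'\mapsto\alpha\zeta_1'+\beta\zeta_2',\qquad\zeta'\mapsto\zeta_1'-\frac PQ\zeta_2'
\]
are bounded by $Ce$ at $\zeta'=\zeta-(P,Q)$. These forms have bounded coefficients, and their determinant is $-g/Q$, which is bounded away from zero. Hence $|\nabla\psi|^2=|\zeta-(P,Q)|^2\leq Ce$.
\end{proof}

We come to the main estimate. The excess gives no information on the set $\{V=0\}$. We get around this by integrating only in directions along which $U$ increases.

\begin{proposition}\label{hardy}
We have
\[
\int_{\Omega\cap\{V=0\}}w\,d\mu+\int_Z\frac Vz\,d\mu\leq C\cE.
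\]
\end{proposition}

\begin{proof}
\emph{Step 1: an estimate on one ray.} In the variables $(r,s)$ we have $d\mu=r^Ndr\,ds$. Since $|E|\geq c$, there is $s_*\in E$ such that
\[
\int_0^\infty e(r,s_*r)\,r^Ndr\leq C\cE,
\]
and such that, at almost every point of the ray $z=s_*r$, the function $V$ is differentiable and Lemma \ref{coercive} holds. Let $\psi_*(r)=|\psi(r,s_*r)|$, and let $f(r)$ be the value of $2|\nabla\psi|\chi_{\{V>0\}}$ at $(r,s_*r)$.

At almost every point of the ray where $V=0$ we have $\psi_*'=w(s_*)>0$. Therefore $-\psi_*'\leq f$ almost everywhere. As $\psi_*$ vanishes for large $r$, we get $\psi_*(r)/r\leq\int_1^\infty f(\lambda r)\,d\lambda$. Jensen's inequality for the probability measure $\frac12\lambda^{-3/2}d\lambda$ and \eqref{theta} yield
\[
\Theta\Big(\frac{\psi_*(r)}r\Big)\leq2\int_1^\infty\lambda^{3/2}\,\Theta\big(f(\lambda r)\big)\,d\lambda.
\]
Because $N\geq2$, we have $\int_1^\infty\lambda^{1/2-N}d\lambda\leq2$. Using Lemma \ref{coercive}(3), we conclude that
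\begin{equation}\label{ray}
\int_0^\infty\Theta\Big(\frac{\psi_*(r)}r\Big)r^Ndr\leq4\int_0^\infty\Theta(f(r))\,r^Ndr\leq C\cE.
\end{equation}

\emph{Step 2: the region $s_*r\leq z\leq s_0r$.} We follow the integral curves of $\sigma$. Set
\[
\Lambda=sa+b,\qquad R(s)=\Big(\frac{\Lambda(s_*)}{\Lambda(s)}\Big)^{1/N},\qquad X(\rho,s)=\rho R(s)\,(1,s),
\]
for $\rho>0$ and $s\in[s_*,s_0]$. By \eqref{bounds}, both $\Lambda$ and $R$ lie between two positive constants. Since $\Lambda'=Na$, we have
\[
\partial_sX=-\frac{\rho R}\Lambda\,\sigma,\qquad d\mu=\rho^NR^{N+1}d\rho\,ds.
\]
In particular $U\circ X$ is decreasing in $s$. Since $|\psi|=U$ where $V=0$, it follows that almost everywhere
\[
\partial_s|\psi\circ X|\leq C\rho\,\big(|\sigma\cdot\nabla V-g^p|\,\chi_{\{V>0\}}\big)\circ X.
\]
Let $M(\rho)=\rho^{-1}\max_{s_*\leq s\leq s_0}|\psi(X(\rho,s))|$. We integrate the last inequality from $s_*$, and use Jensen's inequality, \eqref{theta} and Lemma \ref{coercive}(2). For almost every $\rho$ we obtain
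\[
\Theta(M(\rho))\leq C\,\Theta\Big(\frac{\psi_*(\rho)}\rho\Big)+C\int_{s_*}^{s_0}e(X(\rho,s))\,ds.
\]
By \eqref{ray}, this implies
\begin{equation}\label{M}
\int_0^\infty\Theta(M(\rho))\,\rho^Nd\rho\leq C\cE.
\end{equation}
If $V(X(\rho,s))=0$, then $R(s)w(s)\leq M(\rho)$. By \eqref{bounds}, both $w(s)$ and $s_0-s$ are then at most $C\min(M(\rho),1)$. So the integral of $w$ over these values of $s$ is at most $C\min(M(\rho),1)^2\leq C\Theta(M(\rho))$, and \eqref{M} gives
\[
\int_{\{s_*r\leq z<s_0r\}\cap\{V=0\}}w\,d\mu\leq C\cE.
\]

\emph{Step 3: the region $z<s_*r$.} Consider the values of $r$ such that $V(r,z)=0$ for some $z<s_*r$. For almost all of them, Lemma \ref{coercive}(1) and $2Ks_*\leq1/4$ give
\[
V(r,s_*r)\leq\frac r4+2\int_0^{s_*r}e(r,z)\,dz.
\]
On the other hand $U(r,s_*r)\geq r/2$. So either $\psi_*(r)\geq r/8$, or the last integral is at least $r/16$. In both cases
\[
r\leq Cr\,\Theta\Big(\frac{\psi_*(r)}r\Big)+C\int_0^{s_*r}e(r,z)\,dz.
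\]
We multiply by $r^{N-1}$ and integrate over these values of $r$. By \eqref{ray} we get $\mu(\{z<s_*r\}\cap\{V=0\})\leq C\cE$. As $w\leq2$, this completes the estimate of the first integral in the statement.

\emph{Step 4: the region $Z$.} Let $\kappa=a_0s_0/b_0\in(0,C]$, and parametrize $Z$ by
\[
Y(\rho,\lambda)=(\rho\lambda^{-\kappa},\,s_0\rho\lambda),\qquad\rho>0,\ \lambda\geq1.
\]
Then
\[
\partial_\lambda Y=-\frac{s_0\rho}{b_0}\,\sigma,\qquad d\mu=s_0(1+\kappa)\,\rho^N\lambda^{-N\kappa}\,d\rho\,d\lambda.
\]
For fixed $\rho$, let $t(\lambda)$ and $k(\lambda)$ be the values at $Y(\rho,\lambda)$ of $b_0V/z$ and of $(1-\sigma\cdot\nabla V)\chi_{\{V>0\}}$, respectively. For almost every $\rho$ we have $(\lambda t)'=k-1$ almost everywhere in $\{t>0\}$. Since $\Theta'(0)=0$, it follows that
\[
\lambda^{N\kappa}\big(\lambda^{1-N\kappa}\Theta(t)\big)'=(1-N\kappa)\Theta(t)+\Theta'(t)(k-1-t).
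\]
Let $\eta=\frac12(1-\frac1q)>0$. Distinguishing the cases $|k|\leq\eta t$ and $|k|>\eta t$, we get from \eqref{theta} that $\Theta'(t)k\leq\eta\,t\,\Theta'(t)+C\Theta(k)$. Using \eqref{theta} again,
\[
\lambda^{N\kappa}\big(\lambda^{1-N\kappa}\Theta(t)\big)'\leq-\eta(1+t)\Theta'(t)+C\Theta(k)\leq-\eta\,t+C\Theta(k).
\]
As $t$ vanishes for large $\lambda$, we obtain
\[
\eta\int_1^\infty t\,\lambda^{-N\kappa}d\lambda\leq\Theta(t(1))+C\int_1^\infty\Theta(k)\,\lambda^{-N\kappa}d\lambda.
\]
Now $\Theta(k)\leq Ce$ by Lemma \ref{coercive}(2). Moreover $Y(\rho,1)=X(\rho/R(s_0),s_0)$ and $U$ vanishes at this point, so $t(1)\leq CM(\rho/R(s_0))$. Multiplying by $\rho^N$, integrating in $\rho$ and using \eqref{M}, we conclude that $\int_ZV/z\,d\mu\leq C\cE$.
\end{proof}

\begin{theorem}\label{main}
Let $N\geq2$ and $1<p<\infty$. There is $\delta_0=\delta_0(N,p)>0$ with the following property. If $\phi$ is a norm on $\R^{N+1}$ satisfying \eqref{cil}, and \eqref{close} holds for some $\delta<\delta_0$, then $J$ admits a singular cone of the form
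\[
u(x,z)=\begin{cases}\xi^0(x)\,w\Big(\dfrac{|z|}{\xi^0(x)}\Big)&\text{if }|z|<s_0\,\xi^0(x),\\[6pt]0&\text{otherwise,}\end{cases}
\]
where $s_0>0$, and $w$ is concave and Lipschitz in $[0,s_0]$, with $w(0)>0$ and $w(s_0)=0$. Its free boundary is the double cone $\{|z|=s_0\,\xi^0(x)\}$. If $F$ is regular, one can take the profile $w$ of Lemma \ref{exist}.
\end{theorem}

\begin{proof}
The function $u$ is $1$-homogeneous and is neither zero nor flat. By Proposition \ref{reduction}, it is enough to prove \eqref{min2}.

Suppose first that $F$ is regular. We have $1-g^p\leq\epsilon w$ by \eqref{eps}, and $a_0\leq2\epsilon$. So Lemma \ref{identity} and Proposition \ref{hardy} give, for every competitor $V$,
\[
\int_\Pi\big(L(V)-L(U)\big)\,d\mu\geq(1-C\epsilon)\,\cE.
\]
Since $C$ depends only on $N$ and $p$, we can fix $\epsilon$ so that $C\epsilon\leq1$. We let $\delta_0$ be the corresponding constant in Lemma \ref{limit}.

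For a general $F$, take regular norms $F_j\to F$ which are even in each variable and satisfy \eqref{close} with $\delta_0$. Let $L_j$, $w_j$ and $U_j$ be the associated Lagrangians, profiles and cones. The $w_j$ are concave and $2$-Lipschitz, and they satisfy \eqref{eps}. Up to a subsequence, they converge to a profile $w$ as in the statement, and $U_j\to U$ locally uniformly. Moreover $\nabla U_j\to\nabla U$ and $\chi_{\{U_j>0\}}\to\chi_{\{U>0\}}$ almost everywhere.

Given a competitor $V$ for $U$, choose a Lipschitz function $0\leq\vartheta\leq1$ with bounded support, equal to $1$ near the support of $V-U$. Then $V_j=\vartheta V+(1-\vartheta)U_j$ is a competitor for $U_j$. We have $L_j(V_j)\to L(V)$ and $L_j(U_j)\to L(U)$ boundedly almost everywhere, so \eqref{min2} passes to the limit.
\end{proof}

\begin{corollary}\label{cor}
Let $1<p<\infty$. There is a regular norm on $\R^d$ for which $J$ has a singular cone if and only if $d\geq3$. More precisely, for $d\geq3$ and for every sufficiently large integer $m$, the norm $\phi_m$ in \eqref{example} is regular and real analytic in $\R^d\setminus\{0\}$, and it admits
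\begin{enumerate}
\item a singular cone whose free boundary is singular only at the origin;
\item a singular cone whose free boundary is singular along a subspace of dimension $d-3$.
\end{enumerate}
\end{corollary}

\begin{proof}
The function $\phi_m^2$ is the $\ell^m$ norm of a pair of positive definite quadratic forms. It is therefore uniformly convex, and real analytic outside the origin. We have $\phi_m(x,z)=F_m(|x|,z)$, with
\[
F_\infty\leq F_m\leq2^{\frac1{2m}}\big(1+\tfrac1m\big)^{\frac12}F_\infty.
\]
So Theorem \ref{main} with $N=d-1$ gives (1). For (2), take the cone given by Theorem \ref{main} with $N=2$, and regard it as a function of $(x,z)\in\R^d$ depending only on $(x_1,x_2,z)$. It is a global minimizer by Fubini's theorem, because $\phi_m(\nabla v)\geq F_m(|(\partial_{x_1}v,\partial_{x_2}v)|,\partial_zv)$.

Theorem \ref{flat2} excludes singular cones for $d=2$, and by trivial extension also for $d=1$.
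\end{proof}

\begin{remark}\label{remcr}
In the crystalline case $\phi(x,z)=\max(\xi(x),|z|)$ everything is explicit. The minimizer is $u=(\xi^0(x)-|z|)_+$, and
\[
\sigma=\big((1-s)^{N-1},\,(1-s)^{N-1}-1\big)\quad\text{for }s<1,\qquad\sigma=(0,-1)\quad\text{for }s>1.
\]
Here $F^0(\sigma)=1$, the field $r^{N-1}\sigma$ is divergence free, and $\sigma\cdot\nabla U=L(U)$. Thus the two error terms in \eqref{id} vanish, and $\sigma$ is a calibration.

The same field works for $N=1$. It shows that $(|x|-|z|)_+$ is a singular cone in the plane for the norm $\max(|x|,|z|)$. By Theorem \ref{flat2}, this singularity disappears under any regular approximation of the norm, whereas by Theorem \ref{main} it persists under cylindrical approximations in every higher dimension.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ac} H.~W. Alt and L.~A. Caffarelli, \emph{Existence and regularity for a minimum problem with free boundary}, J. Reine Angew. Math. \textbf{325} (1981), 105--144.

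\bibitem{acf} H.~W. Alt, L.~A. Caffarelli and A. Friedman, \emph{A free boundary problem for quasi-linear elliptic equations}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{11} (1984), 1--44.

\bibitem{cjk} L.~A. Caffarelli, D. Jerison and C.~E. Kenig, \emph{Global energy minimizers for free boundary problems and full regularity in three dimensions}, Contemp. Math. \textbf{350} (2004), 83--97.

\bibitem{ckn} A. Cesaroni, H. Kr\"oner and M. Novaga, \emph{Graphical translators for anisotropic and crystalline mean curvature flow}, arXiv:2107.12082 (2021).

\bibitem{dp} D. Danielli and A. Petrosyan, \emph{Full regularity of the free boundary in a Bernoulli-type problem in two dimensions}, Math. Res. Lett. \textbf{13} (2006), 667--681.

\bibitem{dsj} D. De Silva and D. Jerison, \emph{A singular energy minimizing free boundary}, J. Reine Angew. Math. \textbf{635} (2009), 1--21.

\bibitem{eg} L.~C. Evans and R.~F. Gariepy, \emph{Measure theory and fine properties of functions}, CRC Press, Boca Raton, 1992.

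\bibitem{js} D. Jerison and O. Savin, \emph{Some remarks on stability of cones for the one-phase free boundary problem}, Geom. Funct. Anal. \textbf{25} (2015), 1240--1257.

\bibitem{lwww} H. Lu, S. Wang, J. Wei and Y. Wu, \emph{Entire monotone solutions of the anisotropic Allen--Cahn equation in dimension 5}, arXiv:2608.30904 (2026).

\bibitem{my} C. Mooney and Y. Yang, \emph{The anisotropic Bernstein problem}, Invent. Math. \textbf{235} (2024), 211--232.

\bibitem{morgan} F. Morgan, \emph{The cone over the Clifford torus in $\R^4$ is $\Phi$-minimizing}, Math. Ann. \textbf{289} (1991), 341--354.

\bibitem{oai} OpenAI, \emph{The critical dimension for one-phase Bernoulli minimizers}, preprint (2026), \texttt{github.com/openai/math}.

\bibitem{pet} A. Petrosyan, \emph{On the full regularity of the free boundary in a class of variational problems}, Proc. Amer. Math. Soc. \textbf{136} (2008), 2763--2769.

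\bibitem{sv} O. Savin and E. Valdinoci, \emph{Some monotonicity results for minimizers in the calculus of variations}, J. Funct. Anal. \textbf{264} (2013), 2469--2496.

\bibitem{ssa} R. Schoen, L. Simon and F.~J. Almgren, \emph{Regularity and singularity estimates on hypersurfaces minimizing parametric elliptic variational integrals}, Acta Math. \textbf{139} (1977), 217--265.

\bibitem{tolk} P. Tolksdorf, \emph{Regularity for a more general class of quasilinear elliptic equations}, J. Differential Equations \textbf{51} (1984), 126--150.

\bibitem{weiss} G.~S. Weiss, \emph{Partial regularity for a minimum problem with free boundary}, J. Geom. Anal. \textbf{9} (1999), 317--326.

\end{thebibliography}

\end{document}
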